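\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lema}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathcal P}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\eqnorm}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Uniformly convex renormings and universal spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every modulus of convexity there is a separable uniformly convex Banach space containing an isomorphic copy of every separable space with that modulus. If the modulus has power type $q$, the universal space has modulus at least $t^q$ divided by a power of $\log(1/t)$. The main step is a martingale inequality for James tree sums. We also prove that uniform normal structure implies super-reflexivity, so that the separable spaces whose normal structure coefficient is at least $\lambda>1$ have a separable uniformly convex universal space too.
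\end{abstract}

\maketitle

\section{Introduction}

Enflo \cite{En} proved that a super-reflexive Banach space has an equivalent uniformly convex norm. Pisier \cite{Pi} showed that its modulus of convexity can be taken of {\it power type} $q$ for some $q<\infty$, that is, $\delta(t)\geq ct^q$. Much of the later theory asks how large the modulus can be made on a given space. Garc\'ia-Lirola and Raja \cite{GR} expressed the supremum of the moduli of $X$ through the Szlenk index of $L^2(X)$, and proved that in a UMD space every generalized cotype is dominated by a modulus. Recently, power types for convexity and for smoothness were shown to be attainable by a single norm \cite{FHBL}. Here we consider the renorming problem for many spaces at once. If all the members of a class of separable spaces embed into one uniformly convex space, then they have equivalent norms with a common modulus. Is that enough for the existence of a {\it separable} uniformly convex space containing all of them? If so, how much of the modulus is lost?\\

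Separability is the whole difficulty, since an uncountable $\ell^2$-sum does the job otherwise. Bourgain \cite{Bo} proved that a separable space containing all the separable reflexive spaces contains $C[0,1]$. He asked whether the separable uniformly convex spaces embed at least into one separable reflexive space. Prus \cite{Pr1} answered this for spaces with a finite-dimensional decomposition, and Odell and Schlumprecht \cite{OS} in general. The amalgamation theory of Argyros and Dodos \cite{AD}, continued in \cite{DF,Ku}, gives reflexive universal spaces for many other classes. These constructions do not control the finite-dimensional subspaces. To our knowledge, no separable super-reflexive space was known to contain all the separable spaces with a given modulus. Our main result provides one, with the same critical exponent.

\begin{theo}\label{main}
Let $Y$ be a Banach space, of any density, with an equivalent norm whose modulus of convexity has power type $q$. Then there are a separable Banach space $U$ and constants $c,C>0$ such that
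\[ \delta_U(t)\geq \frac{c\,t^q}{\log^{q+3}(e/t)}\qquad (0<t\leq1) \]
and every separable subspace of $Y$ is $C$-isomorphic to a subspace of $U$.
\end{theo}

Thus $U$ has power type $r$ for every $r>q$. The exponent $q$ cannot be lowered, as $Y$ may contain $\ell^q$. We do not know whether the logarithm can be removed. Applied to an ultrapower, the theorem gives a separable uniformly convex space containing every separable space finitely representable in a given super-reflexive one. It also answers the first question above completely.

\begin{coro}\label{classes}
For a class $\mathcal C$ of separable Banach spaces the following are equivalent.
\begin{itemize}
\item[(i)] Some separable super-reflexive space contains an isomorphic copy of every member of $\mathcal C$.
\item[(ii)] There is a function $\delta:(0,1]\to(0,\infty)$ such that every member of $\mathcal C$ has an equivalent norm with modulus of convexity at least $\delta$.
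\end{itemize}
In particular, there is a sequence $(U_n)$ of separable uniformly convex spaces such that every separable super-reflexive space embeds into some $U_n$.
\end{coro}

The $\ell^2$-sum of the spaces $U_n$ recovers the theorem of Odell and Schlumprecht.\\

Following Schechtman \cite{Sch} and the works above, we place the spaces along the branches of a countable tree. We glue them with the norm of the James tree space \cite{Ja}. That norm is a supremum over families of disjoint segments, and the family norming a martingale may change at every step. The new point is that the segments needed in $N$ steps can be covered efficiently by about $\log N$ systems of disjoint paths which are predictable and only grow. Each system gives a submartingale. The covering is a version of the heavy path decomposition of Sleator and Tarjan \cite{ST} in which no choice is ever revised.\\

Our second result gives a new class to which Corollary~\ref{classes} applies. The {\it normal structure coefficient} $N(X)$ is the infimum of $\diam(A)/r(A)$ over the bounded convex sets $A\subset X$ with more than one point, where $r(A)=\inf_{x\in A}\sup_{y\in A}\|x-y\|$. The space has {\it uniform normal structure} if $N(X)>1$. Such a space is reflexive, by results of Bae \cite{Bae} and Maluta \cite{Ma}. Whether it must be super-reflexive is an old question in metric fixed point theory (see \cite{Am,Pr2} for background), of which we know no earlier solution.

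\begin{theo}\label{uns}
Every Banach space with uniform normal structure has an equivalent uniformly convex norm. Moreover, for each $\lambda>1$ there is a separable uniformly convex space containing an isomorphic copy of every separable space $X$ with $N(X)\geq\lambda$.
\end{theo}

Section 2 introduces the James sums and describes their norm through a counting function. Section 3 contains the martingale inequality and the resulting renorming. Theorem~\ref{main} and Corollary~\ref{classes} are proved in Section 4, and Theorem~\ref{uns} in Section 5.

\section{Trees of norms and James sums}

All spaces are real, $2\leq q<\infty$ and $q'=q/(q-1)$. A norm is {\it $(q,c)$-convex} if
\[ \tfrac12\big(\|x+y\|^q+\|x-y\|^q\big)\geq\|x\|^q+c\|y\|^q \]
for all $x,y$. This property passes to subspaces, quotients and $\ell^q$-sums. A norm has modulus of power type $q$ if and only if it is $(q,c)$-convex for some $c>0$. In that case the dual norm satisfies
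\begin{equation}\label{smooth}
\tfrac12\big(\|x+y\|^{q'}+\|x-y\|^{q'}\big)\leq\|x\|^{q'}+C\|y\|^{q'}
\end{equation}
with $C=C(q,c)$, see \cite{BCL}.\\

A {\it tree} is a countable set $T$ of nonempty finite sequences, ordered by extension, which contains the nonempty initial parts of its elements. Put $[\nu]=\{\mu:\mu\preceq\nu\}$ and $T_\nu=\{\mu:\mu\succeq\nu\}$. For $\mu\preceq\nu$, the set $T_\mu\cap[\nu]$ is the {\it segment} with first node $\mu$ and last node $\nu$. A family of segments is {\it incomparable} if their first nodes are pairwise incomparable. Such segments are disjoint.

A set $D\subset T$ is {\it hereditary} if $[\nu]\subset D$ for all $\nu\in D$. Suppose that $D$ is finite and hereditary, with $n$ maximal elements. Then its largest antichain has $n$ elements. Give each non-maximal node of $D$ a {\it successor}, chosen among its children in $D$. Following successors, we partition $D$ into $n$ segments, called {\it paths}. A segment contained in $D$ can leave a path only through the first node of another one.

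Suppose that every node $\nu$ carries a finite-dimensional space $G_\nu$. Let $V$ be the space of finitely supported functions $x$ on $T$ with $x(\nu)\in G_\nu$. Suppose also that for every $\nu$ we have a norm $\rho_\nu$ on the functions supported in $[\nu]$. If $s$ is a segment with last node $\nu$, we write $\|x\|_s=\rho_\nu(x\one_s)$.

\begin{defi}\label{tree}
Let $K\geq1$ be a power of $2$. These data form a {\it $(q,c,K)$-tree of norms} if
\begin{itemize}
\item[(a)] every $\rho_\nu$ is $(q,c)$-convex;
\item[(b)] $\|x\|_{[\mu]}\leq\|x\|_{[\nu]}$ whenever $\mu\preceq\nu$;
\item[(c)] $\|x\|_{[\nu]}\leq K\|x\|_{[\mu]}$ whenever $\mu\preceq\nu$ and $x$ is supported in $[\mu]$;
\item[(d)] $\sum_i\|x\|_{s_i}^q\leq K^q\|x\|_{[\nu]}^q$ for all disjoint segments $s_i\subset[\nu]$.
\end{itemize}
The {\it James sum} of the tree is the completion of $V$ for the norm
\[ |x|=\sup\Big\{\Big(\sum_i\|x\|_{s_i}^q\Big)^{1/q}: s_1,\dots,s_n\text{ disjoint segments}\Big\}. \]
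\end{defi}

We fix such a tree in this section and the next one, and $C$ denotes constants depending only on $q,c,K$. For segments $s',s_i\subset s$, conditions (b), (c) and (d) give
\begin{align}
\|x\|_{s'}&\leq\|x\|_s &&\text{if $s'$ and $s$ have the same first node},\label{mono}\\
\|x\one_{s'}\|_s&\leq K\|x\|_{s'},\label{ext}\\
\textstyle\sum_i\|x\|_{s_i}^q&\leq K^q\|x\|_s^q &&\text{if the $s_i$ are disjoint}.\label{low}
\end{align}

Let $\D=\{2^j:j\in\mathbb Z\}$. For $x\in V$ put
\[ h_x(\nu)=\sup\{\|x\|_s: s\subset T_\nu\}. \]
This function is nonincreasing along $T$, and $\{h_x>a\}$ is finite and hereditary for every $a\geq0$. Let $n_x(a)$ be the number of maximal elements of that set. Equivalently, $n_x(a)$ is the largest size of an incomparable family of segments with $\|x\|_s>a$. Define
\[ \Theta(x)=\sum_{a\in\D}a^q\,n_x(a). \]
The next lemma is in the spirit of the interpolation formulas for $p$-variation used by Pisier and Xu \cite{PX}.

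\begin{lema}\label{count}
$C^{-1}\Theta(x)\leq|x|^q\leq C\,\Theta(x)$ for all $x\in V$.
\end{lema}

\begin{proof}
Write $h=h_x$ and $n=n_x$. We cover $\{h>0\}$ by disjoint segments, keeping the covered set hereditary. Take a minimal uncovered node $\nu$ of $\{h>0\}$ and a segment $s\subset T_\nu$ with $\|x\|_s>h(\nu)/2$. Cover the segment going from $\nu$ to the last node of $s$, and repeat. This produces finitely many disjoint segments $P_i$, with first nodes $\nu_i$, such that $\sum_i h(\nu_i)^q\leq2^q|x|^q$. An antichain of $\{h>a\}$ meets each $P_i$ at most once, and it meets $P_i$ only if $h(\nu_i)>a$. Therefore
\[ \Theta(x)\leq\sum_i\ \sum_{a\in\D,\ a<h(\nu_i)}a^q\leq2\sum_ih(\nu_i)^q\leq2^{q+1}|x|^q. \]

For the other inequality consider the {\it bands} $\{a<h\leq2a\}$, $a\in\D$. Let $s_i$ be disjoint segments with $\|x\|_{s_i}>0$. Let $s_i'$ be the part of $s_i$ lying in the band of its first node, and let $\mu_i$ be the next node of $s_i$, if there is one. By \eqref{ext},
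\[ \|x\|_{s_i}\leq K\|x\|_{s_i'}+h(\mu_i), \]
where the last term is absent if $s_i'=s_i$. The nodes $\mu_i$ are distinct, and each one with $h(\mu_i)>0$ is minimal in its band. So at most $n(a)$ of them lie in the band of $a$, and $\sum_ih(\mu_i)^q\leq2^q\Theta(x)$.

Now fix $a\in\D$, partition $\{h>a\}$ into $n(a)$ paths, and consider the $s_i'$ lying in the band of $a$. At most $n(a)$ of them contain the first node of a path, and each of these has $\|x\|_{s_i'}\leq2a$. Each of the others lies in a single path. The intersection of a path with the band is empty or a segment $s$ with $\|x\|_s\leq2a$. So \eqref{low} shows that the sum of $\|x\|^q_{s_i'}$ over the whole band is at most $(1+K^q)(2a)^qn(a)$. Summing over $a$ finishes the proof.
\end{proof}

We will also use the norm
\[ B(x)=\sup\Big\{\sum_{s\in S}\|x\|_s: S\text{ an incomparable family of segments}\Big\}, \]
which satisfies $a\,n_x(a)\leq B(x)$.

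\begin{lema}\label{split}
Let $N=2^J$ with $J\geq1$. For $x\in V$ and $a\in\D$, let $x^0_a$, $x^1_a$ and $x^2_a$ be the restrictions of $x$ to $\{h_x\leq a\}$, $\{a<h_x\leq Na\}$ and $\{h_x>Na\}$. Then $\|x_a^0\|_s\leq a$ for every segment $s$, and
\[ \sum_{a\in\D}|x_a^1|^q\leq CJ\,|x|^q,\qquad \sum_{a\in\D}a^{q-1}B(x_a^2)\leq\frac CN\,|x|^q. \]
\end{lema}

\begin{proof}
Write $h=h_x$ and $n=n_x$, and let $b$ range over $\D$. A segment $s$ which meets $\{h\leq a\}$ does so in a final part $s'$, and then $\|x_a^0\|_s=\|x\|_{s'}\leq a$.

Put $y=x_a^1$. By \eqref{ext} we have $h_y\leq K\min(h,Na)$, and $h_y$ vanishes on $\{h\leq a\}$. Hence $n_y(Kb)\leq n(\max(a,b))$ for all $b$, and $n_y(Kb)=0$ if $b\geq Na$. It follows that
\[ \Theta(x_a^1)\leq2K^q\sum_{a\leq b<Na}b^qn(b). \]
When we sum over $a$, each $b$ appears $J$ times. Lemma~\ref{count} gives the first estimate.

If $s$ has first node $\nu$, then $\|x_a^2\|_s\leq Kh(\nu)$, and $\|x_a^2\|_s=0$ unless $h(\nu)>Na$. An antichain has at most $n(b)$ nodes in the band of $b$. Thus $B(x_a^2)\leq2K\sum_{b\geq Na}b\,n(b)$, and
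\[ \sum_aa^{q-1}B(x_a^2)\leq2K\sum_bb\,n(b)\sum_{a\leq b/N}a^{q-1}\leq4KN^{1-q}\Theta(x). \]
Since $q\geq2$, Lemma~\ref{count} gives the second estimate.
\end{proof}

\section{Martingales and renorming of James sums}

By a martingale we mean a finite Walsh-Paley martingale $(f_k)_{k=0}^m$ with values in $V$. So $f_0$ is constant and $df_k=f_k-f_{k-1}=\varepsilon_k\varphi_k(\varepsilon_1,\dots,\varepsilon_{k-1})$, where the $\varepsilon_k$ are independent random signs. An object indexed by $k$ is {\it predictable} if it depends only on $\varepsilon_1,\dots,\varepsilon_{k-1}$. We write $\E_k$ for the conditional expectation given $\varepsilon_1,\dots,\varepsilon_k$. For any seminorm $\pi$ on $V$, the variable $\pi(df_k)$ is predictable and
\begin{equation}\label{pred}
\pi(df_k)\leq\E_{k-1}\pi(f_m).
\end{equation}

The following lemma is the core of the paper.

\begin{lema}\label{online}
Let $N=2^J$ with $J\geq1$, let $a>0$, and let $(f_k)$ be a martingale. For $1\leq k\leq m$ let $S_k$ be a predictable finite family of disjoint segments such that $\|df_k\|_s>a$ for all $s\in S_k$. Assume that, at every point of the probability space, at most $N$ of the families $S_k$ are nonempty. Then
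\[ a^q\,\E\sum_k\#S_k\leq CJ^q\,\E|f_m|^q. \]
\end{lema}

\begin{proof}
Put $R=\sum_k\#S_k$. Let $w_k(\nu)$ be the number of pairs $(l,s)$ with $l\leq k$ and $s\in S_l$ such that the last node of $s$ lies in $T_\nu$. For $0\leq j\leq J$ define
\[ D_k^j=\{\nu:w_k(\nu)\geq2^j\}. \]
These sets are finite, hereditary and predictable. They increase with $k$ and decrease with $j$. Every $s\in S_k$ is contained in $D_k^0$, and $D_k^j$ has at most $2^{-j}R$ maximal elements.

Fix $j$ and an enumeration of $T$. At the first time $k$ at which a node has children in $D_k^j$, we declare the first of these children to be its successor at level $j$. This choice is never changed. We obtain predictable partitions $\PP_k^j$ of $D_k^j$ into paths. A node which starts a path at some time does so at all later times. Hence each path of $\PP_{k-1}^j$ is an initial part of a path of $\PP_k^j$, and different paths have different extensions. Put
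\[ \Phi_k=\sum_{P\in\PP_k^j}\|f_k\|_P^q,\qquad \Phi_0=0. \]
By (a), predictability and \eqref{mono},
\[ \E_{k-1}\Phi_k\geq\sum_{P\in\PP_k^j}\big(\|f_{k-1}\|_P^q+c\|df_k\|_P^q\big)\geq\Phi_{k-1}+c\sum_{P\in\PP_k^j}\|df_k\|_P^q. \]
Also $\Phi_m\leq|f_m|^q$. Summing over $k$ and then over $j$, we get
\begin{equation}\label{gain}
c\,\E\Gamma\leq(J+1)\,\E|f_m|^q,\quad\text{where}\quad\Gamma=\sum_{j=0}^J\sum_{k=1}^m\sum_{P\in\PP_k^j}\|df_k\|_P^q.
\end{equation}

Next we cut each $s\in S_k$ into pieces. If $j<J$, a node of $D_k^j\setminus D_k^{j+1}$ has at most one child in $D_k^j$, because $w_k$ at a node is at least the sum of its values at the children. That child must be its successor at level $j$. Therefore $s\cap(D_k^j\setminus D_k^{j+1})$, if nonempty, is a segment contained in one path of $\PP_k^j$. We take it as a piece. The remaining pieces of $s$ are its nonempty intersections with the paths of $\PP_k^J$. All of these but the first begin at the first node of a path.

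So the segments of $S_k$ give at most $(J+1)\#S_k+\#\PP_k^J$ pieces, and $\#\PP_k^J\leq R/N$. At most $N$ values of $k$ contribute. The total number of pieces is thus at most $(J+2)R$.

By \eqref{ext}, the sum of $\|df_k\|_{s'}$ over the pieces $s'$ of a given $s\in S_k$ is at least $a/K$. By \eqref{low}, the sum of $\|df_k\|_{s'}^q$ over all $k$ and all the pieces obtained at time $k$ is at most $K^q\Gamma$. H\"older's inequality yields
\[ aR\leq K^2\big((J+2)R\big)^{1/q'}\,\Gamma^{1/q}, \]
that is, $a^qR\leq K^{2q}(J+2)^{q-1}\Gamma$. Take expectations and apply \eqref{gain}.
\end{proof}

\begin{prop}\label{ineq}
Let $N=2^J$ with $J\geq1$. If $(f_k)$ is a martingale and $(\theta_k)$ is a predictable sequence with values in $\{0,1\}$ such that $\sum_k\theta_k\leq N$, then
\[ \E\sum_k\theta_k|df_k|^q\leq CJ^{q+1}\,\E|f_m|^q. \]
\end{prop}

\begin{proof}
Fix $a\in\D$. Split the final value $f_m$ at each point as in Lemma~\ref{split}, and put $g_k^i=\E_k[(f_m)^i_a]$ for $i=0,1,2$. These three martingales add up to $(f_k)$. By \eqref{pred} we have $\|dg_k^0\|_s\leq a$ for every $s$. So a segment with $\|df_k\|_s>4a$ satisfies $\|dg_k^1\|_s>a$ or $\|dg_k^2\|_s>a$. Consequently
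\[ n_{df_k}(4a)\leq n_{dg_k^1}(a)+a^{-1}B(dg_k^2). \]
Apply Lemma~\ref{online} to $(g_k^1)$, where $S_k$ is an incomparable family realizing $n_{dg_k^1}(a)$ if $\theta_k=1$, and $S_k$ is empty otherwise. For the other term, \eqref{pred} gives
\[ \E\sum_k\theta_kB(dg_k^2)\leq\E\sum_k\theta_kB(g_m^2)\leq N\,\E B(g_m^2). \]
Therefore
\[ \E\sum_k\theta_k\,a^qn_{df_k}(4a)\leq CJ^q\,\E|(f_m)_a^1|^q+Na^{q-1}\,\E B\big((f_m)_a^2\big). \]
Now sum over $a\in\D$. The left-hand side becomes $4^{-q}\,\E\sum_k\theta_k\Theta(df_k)$, and Lemmas~\ref{count} and~\ref{split} finish the proof.
\end{proof}

We turn this inequality into a norm by the method of Enflo and Pisier.

\begin{theo}\label{renorm}
The James sum of a $(q,c,K)$-tree of norms has an equivalent norm $\eqnorm{\cdot}$ such that
\[ \delta_{\eqnorm{\cdot}}(t)\geq \frac{t^q}{C\log^{q+3}(e/t)}\qquad(0<t\leq1). \]
\end{theo}

\begin{proof}
It is enough to work on $V$. Fix $J\geq1$ and $N=2^J$, and let $\Lambda_J=CJ^{q+1}$ be the constant in Proposition~\ref{ineq}. For $0\leq n\leq N$ define
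\[ u_n(x)=\inf\ \E\Big(2\Lambda_J|f_m|^q-\sum_k\theta_k|df_k|^q\Big). \]
The infimum is over all martingales with $f_0=x$ and all predictable $\{0,1\}$-valued sequences with $\sum_k\theta_k\leq n$. Each $u_n$ is even and $q$-homogeneous. By Proposition~\ref{ineq},
\[ \Lambda_J|x|^q\leq u_n(x)\leq2\Lambda_J|x|^q. \]
For a function $u$ write $Au(x,y)=\frac12(u(x+y)+u(x-y))$. Join two martingales starting at $x+y$ and $x-y$ by a first step from $x$, with $\theta_1=0$ or $\theta_1=1$. This gives
\[ u_n(x)\leq Au_n(x,y),\qquad u_n(x)+|y|^q\leq Au_{n-1}(x,y). \]
The first inequality and local boundedness show that $u_n$ is convex. Put $v_J=(N\Lambda_J)^{-1}\sum_{n=1}^Nu_n$. Sum the second inequality over $1\leq n\leq N$ and use $u_0-u_N\leq\Lambda_J|\cdot|^q$ to obtain
\begin{equation}\label{step}
v_J(x)+\Lambda_J^{-1}|y|^q\leq Av_J(x,y)+2^{-J}\max_\pm|x\pm y|^q.
\end{equation}

The formula $\eqnorm{x}^q=\sum_{J\geq1}J^{-2}v_J(x)$ defines a norm with $|x|\leq\eqnorm{x}\leq2|x|$. Suppose that $\eqnorm{x\pm y}\leq1$ and $\eqnorm{2y}\geq t$. Then $|x\pm y|\leq1$ and $|y|\geq t/4$. Using \eqref{step} for one value of $J$ and convexity for the others, we get
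\[ 1-\eqnorm{x}^q\geq J^{-2}\big(\Lambda_J^{-1}(t/4)^q-2^{-J}\big). \]
Take $J=\lceil C'\log(e/t)\rceil$, with $C'$ so large that $2^{-J}\leq\frac12\Lambda_J^{-1}(t/4)^q$ for all $t\in(0,1]$. Since $1-\eqnorm{x}^q\leq q(1-\eqnorm{x})$, the result follows.
\end{proof}

\section{Universal spaces}

We have to place an arbitrary separable subspace of $Y$ along a branch, with constants that do not depend on the subspace. The construction adapts ideas from the blocking techniques of Johnson and Zippin \cite{JZ} and Odell and Schlumprecht \cite{OS}, and from the slicing method of Ghoussoub, Maurey and Schachermayer \cite{GMS}. We regard $\mathbb N$ as a tree with a single branch, whose segments are the finite intervals.

\begin{prop}\label{branch}
Let $Y$ have a modulus of convexity of power type $q$. There are $c>0$ and $K\geq1$ with the following property. For every separable closed subspace $X\subset Y$ there are a $(q,c,K)$-tree of norms $(G_n,\rho_n)_{n\in\mathbb N}$ and linear maps $R_n:X\to G_n$ such that
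\begin{equation}\label{emb}
K^{-1}\|x\|\leq\sup_n\rho_n(R_1x,\dots,R_nx)\leq\|x\|\qquad(x\in X).
\end{equation}
\end{prop}

\begin{proof}
All constants in this proof depend only on $Y$. The space $Y^*$ is super-reflexive, so by \cite{Pi} it has an equivalent $(r,c_0)$-convex norm for some $r\geq2$ and $c_0>0$. Its quotient $X^*$ then carries two uniformly equivalent norms. One is the dual norm $\|\cdot\|$, which satisfies \eqref{smooth}. The other is an $(r,c_0)$-convex norm $\|\cdot\|_0$.

Let $(x_n)$ be dense in $X$. Starting with $L_0=X^*$ and $H_0=\{0\}$, we choose closed finite-codimensional subspaces $L_0\supset L_1\supset\cdots$ and finite-dimensional subspaces $H_0\subset H_1\subset\cdots$ of $X^*$. We require that $L_n$ annihilates $x_1,\dots,x_n$, and that
\begin{itemize}
\item[(1)] for every $y\in X^*$ there is $u\in H_n\cap(y+L_n)$ such that\\ $\|u\|_0\leq(1+2^{-n})\dist_0(y,L_n)$;
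\item[(2)] $\|u\|\leq(1+2^{-n})\|u+v\|$ for all $u\in H_n$ and $v\in L_{n+1}$.
\end{itemize}
Given $L_n$, we obtain $H_n$ by lifting a fine net of the sphere of $X^*/L_n$. Given $H_n$, we obtain $L_{n+1}$ from Mazur's lemma.

For $n\geq1$ put $F_n=H_n\cap L_{n-1}$. Let $W$ be the space of finitely supported sequences $w=(w_n)$ with $w_n\in F_n$, normed by
\[ \|w\|_W=\Big(\Big\|\sum_nw_n\Big\|^{q'}+\Big(\sum_n\|w_n\|^r\Big)^{q'/r}\Big)^{1/q'}. \]
We need three properties of $W$.

{\it Projections.} We have $\sum_{k\leq n}w_k\in H_n$ and $\sum_{k\geq n+2}w_k\in L_{n+1}$. So (2) gives $\|\sum_{k\leq n}w_k\|\leq2\|\sum_kw_k\|+2\|w_{n+1}\|$. Hence, for every interval $I$,
\begin{equation}\label{W1}
\|w\one_I\|_W\leq C\|w\|_W.
\end{equation}

{\it Upper estimate.} If $w^1,w^2,\dots,w^l$ are supported in successive nonempty intervals, then
\begin{equation}\label{W2}
\Big\|\sum_iw^i\Big\|_W\leq C\Big(\sum_i\|w^i\|_W^{q'}\Big)^{1/q'}.
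\end{equation}
The $\ell^r$ part of the norm satisfies this because $r\geq q'$. For the other part, treat odd and even $i$ separately. We may then assume that the $i$-th interval ends at $n_i$ and the next one starts after $n_i+1$. Put $y_i=\sum_nw_n^i$ and $z_i=y_1+\dots+y_i$. Then $z_i\in H_{n_i}$ and $y_{i+1}\in L_{n_i+1}$. By (2), $\|z_i-y_{i+1}\|^{q'}\geq(1-q'2^{-n_i})\|z_i\|^{q'}$. Now \eqref{smooth} gives
\[ \|z_{i+1}\|^{q'}\leq(1+q'2^{-n_i})\|z_i\|^{q'}+2C\|y_{i+1}\|^{q'}, \]
and \eqref{W2} follows by iteration.

{\it Representation.} For each $y\in X^*$ there are $w_n\in F_n$ such that
\begin{equation}\label{W3}
y=\text{weak}^*\text{-}\sum_nw_n,\qquad\sup_n\|(w_1,\dots,w_n,0,\dots)\|_W\leq C\|y\|.
\end{equation}
Indeed, take $u_n$ as in (1), so that $u_0=0$. Put $w_n=u_n-u_{n-1}\in F_n$ and $m_n=\dist_0(y,L_n)\leq\|y\|_0$. The sequence $(u_n)$ is bounded by $2\|y\|_0$ and converges weak$^*$ to $y$. The midpoint of $u_n$ and $u_{n-1}$ lies in $y+L_{n-1}$, so
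\begin{align*}
c_0\|w_n/2\|_0^r&\leq\tfrac12\big(\|u_n\|_0^r+\|u_{n-1}\|_0^r\big)-m_{n-1}^r\\
&\leq\tfrac12(m_n^r-m_{n-1}^r)+C2^{-n}\|y\|_0^r.
\end{align*}
Summing over $n$ gives \eqref{W3}.

Let $W_n\subset W$ consist of the sequences supported in $[1,n]$. Define $G_n=F_n^*$, let $\rho_n$ be the norm of $W_n^*=G_1\oplus\dots\oplus G_n$, and put $R_nx=x|_{F_n}$. The space $W_n$ embeds isometrically into $X^*\oplus_{q'}\ell^r(X^*)$. So $W_n^*$ is a quotient of $X\oplus_q\ell^{r'}(X)$, which is a subspace of $Y\oplus_q\ell^{r'}(Y)$. Since $1<r'\leq q$, Figiel's estimates \cite{Fi} show that $\ell^{r'}(Y)$ has a modulus of power type $q$. This proves (a), with $c$ depending only on $Y$.

Condition (b) holds because $W_n\subset W_{n+1}$, and (c) follows from \eqref{W1}. For (d), take disjoint intervals $I_i\subset[1,n]$ and $z\in W_n^*$. By \eqref{W1} there are $w^i$, supported in $I_i$, with $\|w^i\|_W\leq C$ and $z(w^i)=\|z\|_{I_i}$. Testing $z$ on $\sum_i\|z\|_{I_i}^{q-1}w^i$ and using \eqref{W2} gives (d). Finally, the upper bound in \eqref{emb} is immediate and the lower bound follows from \eqref{W3}.
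\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Renorm $Y$ to have power type $q$, and take $c$ and $K$ from Proposition~\ref{branch}. For each finite sequence $(d_1,\dots,d_n)$ of nonnegative integers, consider the $(q,c)$-convex norms on $\mathbb R^{d_1}\oplus\dots\oplus\mathbb R^{d_n}$. They form a separable metric space for the distance $\sup_{z\neq0}|\log(\sigma(z)/\sigma'(z))|$. Fix a countable dense subset of it.

Let $T$ consist of all the sequences $\nu=((d_1,\sigma_1),\dots,(d_n,\sigma_n))$ such that each $\sigma_i$ belongs to the countable set fixed for $(d_1,\dots,d_i)$, and the chain $\sigma_1,\dots,\sigma_n$ satisfies (b), (c) and (d) with constant $2K$. With $G_\nu=\mathbb R^{d_n}$ and $\rho_\nu=\sigma_n$, this is a $(q,c,2K)$-tree of norms. Its James sum $U$ is separable. By Theorem~\ref{renorm} it has an equivalent norm with the required modulus.

Let $X\subset Y$ be closed and separable, and take $G_n,\rho_n,R_n$ from Proposition~\ref{branch}. Identify $G_n$ with $\mathbb R^{d_n}$. Multiples of $(q,c)$-convex norms are $(q,c)$-convex, so we can choose $\sigma_n$ in the countable dense sets with
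\[ (2-2^{-n+1})\rho_n\leq\sigma_n\leq(2-2^{-n})\rho_n. \]
These inequalities preserve (b), and they give (c) and (d) with constant $2K$. Thus the pairs $(d_n,\sigma_n)$ determine a branch $\nu_1\prec\nu_2\prec\cdots$ of $T$. If $z$ is supported in $[\nu_n]$, intersecting segments with $[\nu_n]$ and using \eqref{ext} and \eqref{low} gives
\begin{equation}\label{onbranch}
\sigma_n(z)\leq|z|\leq4K^2\sigma_n(z).
\end{equation}

For $x\in X$ consider the series $\sum_nR_nx$, where $R_nx$ is placed at the node $\nu_n$. It converges in $U$. Otherwise, by \eqref{onbranch}, its norms on infinitely many disjoint segments of the branch would be bounded below, contradicting (d) and \eqref{emb}. By \eqref{emb} and \eqref{onbranch}, its sum $Rx$ satisfies $K^{-1}\|x\|\leq|Rx|\leq8K^2\|x\|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classes}]
If (i) holds, restrict a uniformly convex norm of the universal space to obtain (ii). Conversely, let $Y$ be the $\ell^2$-sum of a set of representatives, up to isometry, of all the separable spaces with modulus at least $\delta$. It is uniformly convex by Day's theorem \cite{Day}, so it has an equivalent norm of some power type \cite{Pi}. Theorem~\ref{main} gives (i). For the last assertion, take $U_n$ universal for the modulus $t^n/n$ and use the theorems of Enflo and Pisier.
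\end{proof}

\section{Uniform normal structure}

For $\lambda>1$, say that $X$ has property $(N_\lambda)$ if for every finite set $A\subset X$ there is $x\in\conv(A)$ with
\[ \max_{y\in A}\|x-y\|\leq\lambda^{-1}\diam(A). \]
By compactness, $N(X)\geq\lambda$ implies $(N_\lambda)$. Also by compactness, $(N_\lambda)$ passes to finitely representable spaces and to ultraproducts.

We use a theorem of Brunel and Sucheston \cite{BS}: if $X$ is not reflexive, then a space with an {\it equal signs additive} basis $(e_i)$ is finitely representable in $X$. For such a basis, the norm of $\sum a_ie_i$ does not change if we insert or delete zero coefficients, or if we replace two consecutive coefficients of the same sign by their sum. It does not increase if we replace any two consecutive coefficients by their sum.

\begin{prop}\label{esa}
A Banach space with property $(N_\lambda)$ for some $\lambda>1$ is super-reflexive.
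\end{prop}

\begin{proof}
Otherwise some space $Z$ with an equal signs additive basis has $(N_\lambda)$. Put $b_i=e_{2i-1}-e_{2i}$ and $A_n=\|b_1+\dots+b_n\|$. Deleting a term from $\sum a_ib_i$ does not increase the norm. So if $(A_n)$ is bounded, then $(b_i)$ is equivalent to the basis of $c_0$. In that case $\ell^1$ is finitely representable in $Z$. This is impossible, because the first $m$ unit vectors of $\ell^1$ have diameter $2$ and every point of their convex hull is at distance at least $2(1-1/m)$ from one of them. Hence $(A_n)$ is unbounded.

Fix $m,n\geq2$ and consider the interlaced vectors
\[ y_u=\sum_{i=0}^{n-1}e_{u+im},\qquad u=1,\dots,m. \]
Their mutual distances all equal $A_n$. Let $x=\sum_vp_vy_v$ be a convex combination. Choose $u$ with $p_u\leq1/m$, and put $\beta=1-p_u$ and $\alpha=\sum_{v<u}p_v$. The vector $y_u-x$ has the coefficient $\beta$ at the $n$ places $u+im$. Its other coefficients are nonpositive, and they add up to $-\beta$ between two consecutive such places. So it has the same norm as the vector with the $2n+1$ coefficients
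\[ (-\alpha,\beta,-\beta,\dots,\beta,-\beta+\alpha)=\beta\,(0,1,-1,\dots,1,-1)-\alpha\,(1,0,\dots,0,-1). \]
Thus $\|y_u-x\|\geq(1-1/m)A_n-A_1$. Property $(N_\lambda)$ now gives
\[ \lambda^{-1}A_n\geq(1-1/m)A_n-A_1 \]
for all $m$ and $n$. Since $(A_n)$ is unbounded, this forces $\lambda\leq1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uns}]
The first assertion follows from Proposition~\ref{esa} and Enflo's theorem. Fix $\lambda>1$. For each $\varepsilon>0$, the heights of the $\varepsilon$-separated dyadic trees in the unit balls of the spaces with $(N_\lambda)$ are uniformly bounded. Otherwise an ultraproduct of such spaces would have $(N_\lambda)$ without being super-reflexive. The modulus of convexity given by Enflo's construction \cite{En} depends only on these bounds. So condition (ii) of Corollary~\ref{classes} holds for the separable spaces with $N(X)\geq\lambda$, and the universal space exists.
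\end{proof}

\end{document}
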